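# Integrality versus modularity for diagonals of rational functions: a reciprocity law for the nome

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be the diagonal of a rational function, and assume that its minimal differential operator $L$ has maximal unipotent monodromy (MUM) at the origin. We determine, up to a finite set, the primes that occur in the denominators of the nome of $L$. The answer depends on explicit inequalities between the local exponents, and on a number field $E$ generated by traces of monodromy matrices. If the inequalities fail, almost every prime occurs. If they hold, a large prime is absent exactly when it splits completely in $E$. The same field governs reduction modulo primes: the degree of the algebraic series $f \bmod p$ is $p^{r}$ up to a bounded factor, where $r$ is the residue degree of $p$ in $E$. It follows that *modularity* is equivalent to a congruence of Lucas type, that it forces the Calabi–Yau condition, and that in order two it forces $f$ to be a classical modular form up to an algebraic factor.

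## 1. Introduction

Many series of lattice statistical mechanics and enumerative combinatorics have integer coefficients after one rescaling. Bostan, Boukraa, Christol, Hassani and Maillard [1] traced this *integrality* to a common cause: the Ising $n$-fold integrals, lattice Green functions and binomial sums are all diagonals of rational functions. They contrasted it with *modularity*, which asks that the nome and the Yukawa coupling be integral as well. In their examples modularity sometimes holds and sometimes fails, even for two homomorphic operators. They suggested a link with the Calabi–Yau condition, and left the integrality of the nome as an open problem.

Two kinds of results are known. For hypergeometric operators, the congruences of Dwork [2] led, through the work of Lian and Yau, Zudilin, and Krattenthaler and Rivoal (see [3]), to the classification of Delaygue, Rivoal and Roques [4]. Movasati and Shokri [5] found the primes in the denominators for triangle groups. For other operators, the nome is known to be $p$-integral when the operator carries a suitably normalised Frobenius structure. This idea goes back to Stienstra, and was developed by Kontsevich, Schwarz and Vologodsky [6, 7] and by Beukers and Vlasenko [8]. Vargas-Montoya [9] gave a criterion at one prime in terms of a given Frobenius matrix. These results do not decide which operators are modular.

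The main result of this paper decides it for *every MUM diagonal, of any order*. The mechanism is specific to diagonals. Taking a diagonal is integration over a torus, which is a rational cycle, and it also commutes with the substitution $z_i\mapsto z_i^p$. Because of these two facts, Frobenius carries the operator to one with *Galois conjugate monodromy*. The nome is $p$-integral only if the two operators have the same nome, and we show that the nome determines the operator up to conjugation by a function.

The method also answers, for these series, Deligne's question [10] on how the degree of a diagonal modulo $p$ grows with $p$. Polynomial upper bounds are due to Adamczewski and Bell [11], and finer hypergeometric results to Caruso, Fürnsinn and Vargas-Montoya [12]. We find the exact exponent.

The paper is organised as follows. Section 2 gives the definitions and the statements, and section 3 applies them to the examples of [1]. Section 4 sets up the geometry. Section 5 treats the nome, section 6 the reduction modulo primes, and section 7 modularity. Two proofs are placed in appendices.

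## 2. Series integrality, the nome, and two invariants

### 2.1. MUM diagonals

A series with rational coefficients is *$p$-integral* if $p$ divides none of its denominators. It is *globally bounded* if it is $p$-integral for almost all $p$ (all but finitely many) and has a non-zero radius of convergence at every place of $\mathbb Q$. The *diagonal* of $\sum c_{i_0,\dots,i_m}z_0^{i_0}\cdots z_m^{i_m}$ is $\sum c_{i,\dots,i}\,x^i$.

Put $\theta=x\,d/dx$. We call $f\in1+x\mathbb Q[[x]]$ a **MUM diagonal** if it is the diagonal of a rational function over $\mathbb Q$, regular at the origin, and if its minimal operator has the form
$$L=\theta^n+b_1\theta^{n-1}+\dots+b_n,\qquad n\ge2,\quad b_i\in\mathbb Q(x),\quad b_i(0)=0 .$$
This operator is Fuchsian with rational exponents [13]. It has a basis of solutions $y_0=f,y_1,\dots,y_{n-1}$ with $y_j-(\log x)^j/j!\in x\mathbb Q[[x]][\log x]$. The nome, the Wronskians and (for $n\geq3$) the Yukawa coupling are
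$$q=\exp(y_1/y_0),\qquad W_k=\det(\theta^iy_j)_{0\le i,j<k},\qquad K=W_1^3W_3/W_2^3 .$$
The recurrences for the $y_j$ show that these series have non-zero radius of convergence at every place. Only the set of primes in their denominators is at issue. As in [1], $L$ is **modular** if $f$, $q$, and $K$ as a series in $q$, are globally bounded.

### 2.2. The trace field and the stability inequalities

Let $V$ be the space of solutions of $L$. The **trace field** of $L$ is
$$E=\mathbb Q\big(\operatorname{tr}(g)^n/\det(g)\ :\ g\in GL(V)\text{ in the monodromy group}\big).$$

Let $\varepsilon_1(a)\le\dots\le\varepsilon_n(a)$ be the exponents of $L$ at $a\in\mathbb P^1(\mathbb C)$, and put
$$\delta_k=k(k-1)+\sum_{a\in\mathbb P^1}\ \sum_{i=1}^k\big(\varepsilon_i(a)-i+1\big).\tag{1}$$
Only the singular points, including the apparent ones, contribute. Fuchs' relation reads $\delta_n=0$. We call $L$ **stable** if $\delta_k>0$ for $1\le k\le n-1$.

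### 2.3. Main results

In the following statements $f=\sum a_mx^m$ is a MUM diagonal.

**Theorem 1.** *The field $E$ is a finite Galois extension of $\mathbb Q$. The $W_k$, and $K$ as a series in $x$, are always globally bounded.*

*(a) If $L$ is not stable, then $q$ is $p$-integral for only finitely many $p$.*

*(b) If $L$ is stable, then for almost all $p$, the nome $q$ is $p$-integral if and only if $p$ splits completely in $E$.*

**Theorem 2.** *Let $r_p$ be the residue degree of $p$ in $E$. There is a constant $B$ such that, for almost all $p$,*
$$p^{r_p}/B\ \le\ [\mathbb F_p(x,f\bmod p):\mathbb F_p(x)]\ \le\ B\,p^{r_p}.$$

**Theorem 3.** *The following are equivalent.*

1. *$L$ is modular.*
2. *$q$ is $p$-integral for a set of primes of upper density greater than $1/2$.*
3. *$L$ is stable and $E=\mathbb Q$.*
4. *There is a constant $B$ such that, for almost all $p$, the series $f^{p-1}\bmod p$ is a root of a non-zero $\Pi\in\mathbb F_p[x,X]$ with $\deg_X\Pi\le B$ and $\deg_x\Pi\le Bp$.*

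*If they hold, $L$ is conjugated to its adjoint by an algebraic function, and a subgroup of finite index of the monodromy group lies in $SL_n(\mathbb Z)$ in a suitable basis. If moreover $n=2$, then*
$$f=A(x)\cdot{}_2F_1\Big(\big[\tfrac1{12},\tfrac5{12}\big],[1];\frac{1728}{J(x)}\Big),\qquad J(x)=j(c\,q^{\ell}),\tag{2}$$
*with $A$ and $J$ algebraic, $c\in\mathbb C^\times$ and $\ell\in\mathbb Q_{>0}$. Here $j$ is the modular invariant as a function of the nome.*

For $n=4$, conjugation to the adjoint is the Calabi–Yau condition that the exterior square has order five (see [1, 14]). For diagonals, this condition is thus a *consequence* of the integrality of the nome.

**Corollary 4.** *If the Lucas congruences $a_{i+pm}\equiv a_ia_m \pmod p$, $0\le i<p$, hold for almost all $p$, then $L$ is modular. If only $a_{pm}\equiv a_m\pmod p$ holds for almost all $p$, then $E=\mathbb Q$, so $L$ is modular if and only if it is stable.*

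## 3. The criterion on examples

### 3.1. Hypergeometric operators as a toy example

Take $\theta^n-x\prod(\theta+\alpha_i)$, with rational non-integers $\alpha_1\le\dots\le\alpha_n$. Its analytic solution is the Hadamard product of the series $(1-x)^{-\alpha_i}$, hence a diagonal. Formula (1) gives
$$\delta_k=\min\Big(\sum_{i\le k}\alpha_i,\ \sum_{i>k}(1-\alpha_i)\Big),$$
so stability means $0<\alpha_i<1$ for all $i$. For $n\ge3$, Levelt's rigidity theorem and Lemma 5 below show that $E$ is generated by the coefficients of $\prod_j(X-e^{2\pi i\alpha_j})$. This agrees with [4].

For the parameters $(\frac14,\frac13,\frac12,\frac34)$, the prime $11$ was seen in [1] to enter the nome at order twelve. Here $E=\mathbb Q(\sqrt{-3})$. With finitely many exceptions, the primes in the denominators are therefore those with $p\equiv2 \pmod 3$.

The proof in section 5 compares this nome with the nome for the conjugate parameters $(\frac14,\frac12,\frac23,\frac34)$. The two series $\log(q/x)$ begin with $\frac{19}{96}x$ and $\frac{29}{96}x$. These agree modulo $5$ and differ modulo $11$, which accounts for the observation.

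The operators $H_{2,2}$, $H_{3,3}$ and $H_{2,3}$ of [1] have trace fields $\mathbb Q(i)$, $\mathbb Q(\sqrt{-3})$ and $\mathbb Q(i,\sqrt{-3})$.

### 3.2. Two homomorphic operators

The Batyrev–van Straten operator $B_2$ of [1] annihilates
$$\mathcal S=\sum_m\binom{2m}{m}\sum_k\binom mk^2\binom{2k}k\binom{2m-2k}{m-k}x^m .$$
The minimal operator of $(2\theta+1)\mathcal S$ has the same monodromy. It is the operator $\mathcal B_2$ of [1], conjugated by $x$. Both have exponents $0,0,0,0$ at the origin. The other exponents are as follows.

| series | at $1/16$ and $1/64$ | at $\infty$ | $(\delta_1,\delta_2,\delta_3)$ |
|---|---|---|---|
| $\mathcal S$ | $0,1,1,2$ | $\frac12,1,1,\frac32$ | $(\frac12,\frac32,\frac12)$ |
| $(2\theta+1)\mathcal S$ | $0,0,1,2$ | $1,1,\frac32,\frac52$ | $(1,0,-\frac12)$ |

The first series satisfies the Lucas congruences [15], so its operator is modular. The second operator is not stable, so almost every prime occurs in the denominators of its nome.

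### 3.3. Lattice Green functions

Let $a_m$ be the constant term of $\Lambda^m$, where $\Lambda$ is a Laurent polynomial over $\mathbb Z$. Then $f$ is a diagonal and $a_{pm}\equiv a_m \pmod p$. So, whenever $f$ is a MUM diagonal, its modularity can be read off the exponents. If the origin is the only interior lattice point of the Newton polytope of $\Lambda$, the Lucas congruences hold [16], and modularity is automatic. No smoothness or symmetry of $\Lambda$ is required.

## 4. MUM diagonals as periods

### 4.1. Conjugate monodromy representations

For $s\in\operatorname{Aut}(\mathbb C)$, let $V^s$ be the representation obtained by applying $s$ to the monodromy matrices.

**Lemma 5.** *The representation $V$ is irreducible on every subgroup of finite index. Two conjugates $V^s$ and $V^{s'}$ are isomorphic on some subgroup of finite index if and only if $s$ and $s'$ agree on $E$.*

*Proof.* Since $L$ is minimal and Fuchsian, $V$ is spanned by the branches of $f$. A non-zero subrepresentation contains a vector fixed by the monodromy $T$ at $0$, hence contains $f$. So $V$ is irreducible. On a subgroup of finite index it remains semisimple, and it is indecomposable because every positive power of $T$ has a single Jordan block.

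If $V^s\simeq V^{s'}$ on a normal subgroup of finite index, Schur's lemma shows that they differ by a character. This does not change $\operatorname{tr}^n/\det$. Conversely, assume that $s$ and $s'$ agree on $E$. The determinants have finite order, because the exponents are rational. On the identity component of the Zariski closure of the monodromy of $V^s\oplus V^{s'}$, the two traces therefore have equal $n$-th powers. They agree at the identity, so they are equal. ∎

Put $d=n-1$.

**Proposition 6.** *The local system $V$ is a direct summand of the homology $H_d(Y_x,\mathbb C)$ of a smooth projective family of $d$-dimensional varieties, defined over $\overline{\mathbb Q}$.*

This is a converse to Christol's maximal weight theorem [17]. It is proved in Appendix A. It shows in particular that $V$ has finitely many conjugates, so $E$ is a number field. Let $\Sigma$ be the set of embeddings of $E$ in $\mathbb C$, and let $1\in\Sigma$ be the inclusion.

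Choose a smooth projective curve $C$ and a finite cover $x:C\to\mathbb P^1$, over $\overline{\mathbb Q}$, with two properties. First, the pullback of $V^s$ depends only on $s|_E$. Second, the family has a projective semistable model $\pi:Y\to C$ [18]. On an open subset of $C$ we obtain local systems $V_s$, $s\in\Sigma$. They are summands of the homology, and they are pairwise non-isomorphic on every subgroup of finite index.

Fix a point $o\in C$ above $0$ and an étale local coordinate $t$ with $x=t^e$. Put $\vartheta=t\,d/dt=e\theta$ and $N=\partial/\partial\log t$. The logarithm of the monodromy at $o$ acts on solutions as $2\pi iN$.

### 4.2. The Hodge flag

The bundle $H=R^d\pi_*\Omega^\bullet_{Y/C}(\log)$ is the canonical extension, with nilpotent residues, of the Gauss–Manin connection [19]. Put $H^{\rm top}=\pi_*\Omega^d_{Y/C}(\log)\subset H$. The connection is semisimple [20]. Let $M_s$ be a simple summand, over $\overline{\mathbb Q}$, whose *solutions* (horizontal linear forms) make up $V_s$.

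**Lemma 7.** *The bundle $M_s$ has a flag of subbundles $F_1\subset\dots\subset F_n=M_s$, with $F_k$ of rank $k$, having the following properties.*

*(a) Horizontal maps $M_s\to H$ send $F_1$ into $H^{\rm top}$. Horizontal maps $H\to M_s$ send $H^{\rm top}$ into $F_1$.*

*(b) If a rational section $\omega_s$ generates $F_1$ at $o$, then $\omega_s,\vartheta\omega_s,\dots,\vartheta^{k-1}\omega_s$ is a basis of $F_k$ at $o$.*

*(c) $\deg M_s=0$, and $\deg F_k>0$ for $0<k<n$.*

*Proof.* By [20, Prop. 1.13], the isotypic component of $M_s$ in $H$ is a tensor product $M_s\otimes U$ of a polarised complex variation of Hodge structure and a constant complex Hodge structure. For homogeneous $u\in U$, the copy $M_s\otimes u$ is a filtered direct summand of $H$.

The powers of the residue at $o$ are morphisms of the limit mixed Hodge structure [21], so they are strict for the Hodge filtration. The $d$-th power is non-zero on $M_s\otimes u$, hence also on its associated graded space. The Hodge degrees of $H$ lie in $[0,d]$. So this copy has rank one in each of these degrees, and the residue induces isomorphisms between consecutive graded pieces. In particular $U$ has a single Hodge type. This gives (a), shows that the flag is defined over $\overline{\mathbb Q}$, and with Griffiths transversality gives (b).

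The degree of $M_s$ is zero because the residues are nilpotent. The degree of $F_k$ is the integral of the Chern form of the Hodge metric. By Griffiths' formula this form is non-negative, and it is positive wherever the Kodaira–Spencer map leaving $F_k$ is non-zero [22]. So (c) follows from (b). ∎

Fix such sections $\omega_s$ over $\overline{\mathbb Q}$. By (b), $\omega_s$ is annihilated by a MUM operator in $\vartheta$. Hence $M_s$ has a basis of solutions $\lambda_{s,0},\dots,\lambda_{s,d}$ with
$$u_{s,j}:=\lambda_{s,j}(\omega_s)\in\frac{(\log t)^j}{j!}+t\,\overline{\mathbb Q}[[t]][\log t],\qquad N\lambda_{s,j}=\lambda_{s,j-1}.$$
The solutions without logarithm are the multiples of $\lambda_{s,0}$. We write $u_s=u_{s,0}$.

In a canonical extension, the order of a section $v$ at a point with parameter $z$ is the least power of $z$ occurring in the functions $\lambda(v)\in\mathbb C((z))[\log z]$, where $\lambda$ runs over the solutions. The operator $L$ corresponds to a rational section $\xi$ of $M_1$: its solutions are the functions $\lambda(\xi)$. We normalise $\xi$ by $\lambda_{1,0}(\xi)=f$. It is regular at $o$.

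### 4.3. The meaning of stability

The next lemma is a special case of Simpson's uniqueness principle for stable transverse filtrations [23].

**Lemma 8.** *Let $v\neq0$ be a rational section of $M_1$, and let $G_k$ be the subbundle generically spanned by $v,\dots,\vartheta^{k-1}v$. Then $v$ lies in $F_1$ if and only if $\deg G_k>0$ for $0<k<n$. In particular, $L$ is stable if and only if $\xi$ lies in $F_1$.*

*Proof.* If $v$ lies in $F_1$, then $G_k=F_k$. Otherwise $v$ lies in $F_{j+1}$ and not in $F_j$, for some $1\le j<n$. By Lemma 7(b), the map $G_{n-j}\to M_1/F_j$ is generically bijective. So $\deg G_{n-j}\le-\deg F_j<0$.

Now take $v=\xi$ and put $\kappa=k(k-1)/2$. The expression $\xi\wedge\nabla\xi\wedge\dots\wedge\nabla^{k-1}\xi$ is a rational section of $\det G_k\otimes(\Omega^1_C)^{\kappa}$. Its values on solutions are the $k\times k$ Wronskians of solutions of $L$. At a point of ramification index $m$ above $a$, its order is therefore $m(\varepsilon_1(a)+\dots+\varepsilon_k(a))-\kappa$. Summing over $C$ and using the Riemann–Hurwitz formula gives $\deg G_k=\deg(x)\,\delta_k$. ∎

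### 4.4. The nome determines the operator

**Lemma 9.** *(a) If $u_s/f$ is algebraic, then $s=1$ and $\xi$ lies in $F_1$.*

*(b) The same conclusion holds if $u_{s,1}/u_s-\lambda_{1,1}(\xi)/f$ is constant.*

*(c) If $\sum_{s\in\Sigma}c_s\,\vartheta u_s/u_s$ is algebraic, with $c_s\in\mathbb Z$, then all $c_s$ vanish.*

The proof is in Appendix B.

## 5. A reciprocity law for the nome

### 5.1. Local diagonals

Let $\mathcal P$ be the finite set of points of $\pi^{-1}(o)$ at which $d+1$ components meet. At each $P\in\mathcal P$ choose étale coordinates with $t=z_0\cdots z_d$. On the formal neighbourhood of $P$, a section $v$ of $H$ is represented by a form $g(z)\,\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_d}{z_d}$. Put
$$D_P(v)=\operatorname{Diag}(g)(t).$$
For an exact form, $g=\sum_i(z_i\partial_i-z_0\partial_0)g_i$ has zero diagonal. So $D_P$ is well defined, and it is horizontal. By Cauchy's formula it is $(2\pi i)^{-d}$ times integration over the vanishing torus $\gamma_P\in H_d(Y_t,\mathbb Q)$.

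The classes $\gamma_P$ span the image of $N^d$ [19, 24]. Since $N^d\ne0$ on $V_1$, there is $\mathbf a\in\overline{\mathbb Q}^{\mathcal P}$ such that $\sum\mathbf a_P\gamma_P$ is a non-zero element of the $V_1$-isotypic part of the homology. More generally, say that $\mathbf a$ has *type $s$* if this sum is a non-zero element of the $V_s$-isotypic part. Because the $\gamma_P$ are rational classes,
$$\mathbf a\text{ has type }s\ \Longrightarrow\ \sigma\mathbf a\text{ has type }\sigma s,\qquad\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q).\tag{3}$$
Fix one Galois orbit of such vectors. It is finite, and every type occurs in it.

If $\mathbf a$ has type $s$, then $D_{\mathbf a}=\sum\mathbf a_PD_P$ is a non-zero solution of $H$ without logarithm. It is a multiple of $\lambda_{s,0}$ on each copy of $M_s$, and it vanishes on the other simple summands. Hence there are horizontal maps $\iota_{\mathbf a}:M_s\to H$ and $\mathrm{pr}_{\mathbf a}:H\to M_s$ with
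$$D_{\mathbf a}=\lambda_{s,0}\circ\mathrm{pr}_{\mathbf a},\qquad \mathrm{pr}_{\mathbf a}\circ\iota_{\mathbf a}=\mathrm{id}.\tag{4}$$

### 5.2. The action of Frobenius

All the algebraic data chosen so far are defined over a Galois number field $\tilde E\supset E$. They extend over its ring of integers once finitely many primes are inverted. From now on $p$ is large. In particular $p>n$, $p\nmid e$, $p$ is unramified in $\tilde E$, the model of $Y\to C$ is semistable, and its Hodge and de Rham sheaves are locally free.

Let $\mathcal O$ be the ring of Witt vectors of $\overline{\mathbb F}_p$, and choose any embedding $\tilde E\subset\mathcal O[1/p]$. The Frobenius of $\mathcal O$ induces an element $\sigma\in\operatorname{Gal}(\tilde E/\mathbb Q)$. Put $R=\mathcal O[[t]]$. Extend Frobenius to a map $\varphi$ by $\varphi(t)=t^p$ and $\varphi(\log t)=p\log t$.

Logarithmic crystalline cohomology provides a $\varphi$-semilinear endomorphism $\Phi$ of $H\otimes R$ with
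$$\vartheta\Phi=p\,\Phi\vartheta,\qquad \Phi(H^{\rm top}\otimes R)\subset p^d\,H\otimes R.\tag{5}$$
See [25, §6] and [26, Thm 6.2], or the account in [7, §3]. The map $\Phi$ is compatible with étale localisation, and wherever Frobenius lifts it is induced by the lift. Near $P$ we use the lift $z_i\mapsto z_i^p$. It multiplies $\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_d}{z_d}$ by $p^d$ and commutes with diagonals. Hence $D_P\Phi=p^d\varphi D_P$, and
$$D_{\sigma\mathbf a}\circ\Phi=p^d\,\varphi\circ D_{\mathbf a}.\tag{6}$$

**Proposition 10.** *For every $s\in\Sigma$ there are $\eta\in M_{\sigma s}\otimes R$ and constants $c_{ji}\in\mathcal O[1/p]$ with*
$$\lambda_{\sigma s,j}(\eta)=p^{-j}\varphi(u_{s,j})+\sum_{i<j}c_{ji}\,\varphi(u_{s,i}),\qquad0\le j\le d.\tag{7}$$
*The elements $\eta,\vartheta\eta,\dots,\vartheta^d\eta$ form a basis of $M_{\sigma s}\otimes R$.*

*Proof.* Take $\mathbf a$ of type $s$ and put
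$$\eta=p^{-d}\,\mathrm{pr}_{\sigma\mathbf a}\,\Phi\,\iota_{\mathbf a}(\omega_s).$$
It lies in $M_{\sigma s}\otimes R$ by (3), (5) and Lemma 7(a). Equations (4) and (6) give (7) for $j=0$.

If $\omega_s$ is annihilated by $\vartheta^n+\sum\beta_i\vartheta^{n-i}$, then by (5) $\eta$ is annihilated by $\vartheta^n+\sum p^i\varphi(\beta_i)\vartheta^{n-i}$. The $\varphi(u_{s,i})$ form a basis of solutions of the latter operator, so $\lambda_{\sigma s,j}(\eta)$ is a combination of them. Applying $N^j$, and using $N\varphi=p\varphi N$, gives (7).

Write $\eta=\sum g_i\vartheta^i\omega_{\sigma s}$ with $g_i\in R$. The case $j=0$ gives $g_0(0)=1$. Modulo $t$, the matrix of the $\vartheta^i\eta$ in the basis $\vartheta^i\omega_{\sigma s}$ is therefore unitriangular. ∎

### 5.3. Integrality of the Wronskians

**Lemma 11.** *For $v_0,\dots,v_{k-1}\in M_s\otimes R$, the determinant $\det(\lambda_{s,j}(v_i))_{0\le i,j<k}$ lies in $R$.*

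*Proof.* These determinants are annihilated by $N$. So they generate an $R$-submodule $\mathfrak m_s$ of $\mathcal O[1/p][[t]]$. It is generated by the minors
$$\Delta_{s,I}=\det(\vartheta^iu_{s,j})_{i\in I,\,j<k},$$
where $I$ runs over the $k$-element subsets of $\{0,\dots,d\}$. Their constant terms are $0$ or $1$. Thus
$$\mathfrak m_s\subset R+t^m\mathcal O[1/p][[t]]\quad\text{for all }s\tag{8}$$
holds with $m=1$.

Now compute $\mathfrak m_{\sigma s}$ in the basis $\vartheta^i\eta$. By (7), it is generated by the elements $p^{w(I)}\varphi(\Delta_{s,I})$, where
$$w(I)=\sum_{i\in I}i-\frac{k(k-1)}2\ \ge\ 0.$$
So (8) for $m$ implies (8) for $pm$. Letting $m$ grow gives $\mathfrak m_s\subset R$. ∎

Taking $v_i=\vartheta^i\xi$ shows that $W_k$ is $p$-integral. Since $W_k(0)=1$, so is $K$ as a series in $x$.

### 5.4. Proof of Theorem 1

For $v\in M_s\otimes R$ with $\lambda_{s,0}(v)\in R^\times$, define a series $h(v)$ without constant term by
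$$\lambda_{s,1}(v)/\lambda_{s,0}(v)=\log t+\text{constant}+h(v).$$
Lemma 11 with $k=2$ shows that $h(v)-h(v')\in R$ for any two such elements of $M_s\otimes R$.

Put $h_s=h(\omega_s)$ and $h=h(\xi)$. These series lie in $\tilde E[[t]]$ and do not depend on $p$. We have $q=x\exp(e\,h)$.

Let $s$ be the embedding with $\sigma s=1$. The element $\eta$ of Proposition 10 lies in $M_1\otimes R$, and (7) gives $h(\eta)=\varphi(h_s)/p$. Therefore
$$h-\varphi(h_s)/p\in R.\tag{9}$$
Since $p\nmid e$, the nome is $p$-integral if and only if $\exp(h)\in R$. By the Dieudonné–Dwork lemma, this means $h-\varphi(h)/p\in R$. Comparing with (9), we obtain
$$q\text{ is }p\text{-integral}\iff h-h_s\in pR .$$

There are only finitely many series $h-h_s$. For large $p$, the first non-zero coefficient of each non-zero one is a unit of $\mathcal O$. So $q$ is $p$-integral if and only if $h=h_s$.

By Lemma 9(b), this equality forces $s=1$ and $\xi\in F_1$, and the converse is clear. By Lemma 8, $\xi\in F_1$ means that $L$ is stable. The condition $s=1$ means that the chosen prime of $E$ above $p$ has degree one. It remains to show that $E$ is Galois. This is done at the end of the next section. ∎

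## 6. MUM diagonals modulo primes

In this section series are reduced modulo $p$, and $\mathcal F\subset\overline{\mathbb F}_p((t))$ is the function field of the reduction of $C$. "Bounded" means independently of $p$. We use the following remark.

$(*)$ *If $g\in\tilde E[[t]]$ reduces, at infinitely many primes, to a function on $C$ of bounded degree, then $g$ is algebraic.*

Indeed, a fixed finite set of monomials $x^ig^j$ is then linearly dependent modulo infinitely many primes. All maximal minors of its coefficient matrix must vanish.

### 6.1. The upper bound

Let $\mathrm{Fr}$ be the absolute Frobenius of $C$ modulo $p$. The relative Cartier operator on top forms [25, Thm 4.12] is a bundle map $\mathcal C:H^{\rm top}\to\mathrm{Fr}^*H^{\rm top}$. In the coordinates at $P$, it keeps exactly the monomials whose exponents are all congruent modulo $p$. It therefore preserves diagonals, as in [10]: if $\mathcal Cv=\sum g_i\otimes v_i$, then $D_P(v)=\sum g_iD_P(v_i)^p$. Hence
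$$D_{\sigma\mathbf a}(v)=\sum g_iD_{\mathbf a}(v_i)^p.$$

Let $\mathbf a$ have type $s$. By Lemma 7(a), the composite $\mathrm{Fr}^*(\mathrm{pr}_{\mathbf a})\circ\mathcal C\circ\iota_{\sigma\mathbf a}$ is a map of line bundles $F_1(M_{\sigma s})\to F_1(M_s)^{\otimes p}$. It sends $\omega_{\sigma s}$ to $A_s\,\omega_s^{\otimes p}$ for some $A_s\in\mathcal F$. Using (4), we get
$$u_{\sigma s}=A_s\,u_s^{\,p},\qquad \operatorname{div}A_s\ge\operatorname{div}\omega_{\sigma s}-p\operatorname{div}\omega_s.\tag{10}$$
So $A_s$ has degree $O(p)$, and its poles lie in the reduction of a fixed finite set.

By (10), $\vartheta^iu_1/u_1\in\mathcal F$ for all $i$. Since $\xi$ is a combination of the $\vartheta^i\omega_1$, it follows that $f/u_1\in\mathcal F^\times$.

Put $m=[\mathcal F(u_1):\mathcal F]$. The degree of $f$ over $\mathbb F_p(x)$ equals its degree over $\overline{\mathbb F}_p(x)$, so it lies between $m$ and $m\deg(x)$.

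Let $\Omega\subset\Sigma$ be the $\sigma$-orbit of $1$. Its size $r$ is the residue degree of the chosen prime of $E$. Iterating (10) gives $u_1^{p^r-1}\in\mathcal F$. So $m\le p^r-1$, and $u_1^m\in\mathcal F$ by Kummer theory.

### 6.2. The lower bound

For each point $z$ of the reduced curve, extend $\operatorname{ord}_z$ to $\mathcal F(u_1)$. This field contains every $u_s$ with $s\in\Omega$. Put
$$\nu(z)=(\operatorname{ord}_zu_s)_{s\in\Omega}\in\mathbb Q^\Omega,\qquad\alpha(z)=(\operatorname{ord}_zA_s)_{s\in\Omega}\in\mathbb Z^\Omega .$$
By (10), $\alpha(z)=S\nu(z)$, where $(S\nu)_s=\nu_{\sigma s}-p\nu_s$. We have $|\det S|=p^r-1$.

Let $\mathcal L$ be the group generated by $\mathbb Z^\Omega$ and the $\nu(z)$. Then $S\mathcal L\subset\mathbb Z^\Omega$. So an element of $\mathcal L/\mathbb Z^\Omega$ is determined by its coordinate at $s=1$, which lies in $m^{-1}\mathbb Z/\mathbb Z$. Hence
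$$[\mathbb Z^\Omega:S\mathcal L]\ \ge\ (p^r-1)/m .$$
It suffices to show that the $\alpha(z)$ generate a subgroup of bounded index in $\mathbb Z^\Omega$.

We bound multiplicities as Igusa did for the Hasse invariant. By (10), $A_s$ satisfies the same equation of order $n$ as $u_{\sigma s}$. Outside a fixed finite set, this equation is non-singular and $A_s$ is regular. There, $\operatorname{ord}_zA_s$ is congruent modulo $p$ to one of $0,\dots,d$. Since $\deg A_s=O(p)$, only a bounded number of points have $\operatorname{ord}_zA_s\ge p$. So, apart from a bounded number of exceptional points, $\alpha(z)\in\{0,\dots,d\}^\Omega$.

If these small vectors span $\mathbb Q^\Omega$, they generate a subgroup of bounded index. Otherwise they are all orthogonal to a non-zero integer vector $(c_s)$, taken from a finite list independent of $p$. The form $\sum c_s\,dA_s/A_s$ then has only simple poles, all at exceptional points. Consequently
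$$\sum_{s\in\Omega} c_s\,\frac{\vartheta u_{\sigma s}}{u_{\sigma s}}=\sum_{s\in\Omega} c_s\,\frac{\vartheta A_s}{A_s}$$
is a function of bounded degree. By $(*)$ and Lemma 9(c), this happens for only finitely many $p$.

So the degree of $f\bmod p$ is $p^r$ up to a bounded factor. This holds for *every* choice of a prime of $E$ above $p$. For large $p$, all these primes therefore have the same residue degree. By Chebotarev's theorem, an element of $\operatorname{Gal}(\tilde E/\mathbb Q)$ that fixes one embedding of $E$ fixes them all. Thus $E$ is Galois, and Theorems 1 and 2 are proved. ∎

## 7. Modularity, Lucas congruences and the Calabi–Yau condition

### 7.1. The equivalences of Theorem 3

If $q$ is $p$-integral, so is its compositional inverse $x(q)$. The equivalence of (1), (2) and (3) in Theorem 3 then follows from Theorem 1, because the split primes have density $1/[E:\mathbb Q]$.

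Assume condition (3). Then $f=\rho u_1$ for a fixed function $\rho$ on $C$, and (10) gives $f^{p-1}=\rho^{p-1}/A_1$ modulo $p$. This is a function of degree $O(p)$ on $C$, which gives condition (4).

Assume condition (4). The degree of $f\bmod p$ is then $O(p)$, so $E=\mathbb Q$ by Theorem 2. The function $\rho_p=f/u_1\in\mathcal F$ satisfies $\rho_p^{\,p-1}=A_1f^{p-1}$. By (10) and the assumption, the right-hand side has degree $O(p)$ on $C$. So $\rho_p$ has bounded degree, and $f/u_1$ is algebraic by $(*)$. Lemmas 9(a) and 8 show that $L$ is stable.

### 7.2. Consequences of modularity

Assume that $L$ is stable and $E=\mathbb Q$. Then $V_1$ is isomorphic to its complex conjugate, and hence, by the polarisation, to its dual. So $M_1\simeq M_1^\vee$.

In $M_1^\vee$, the successive derivatives of a section of the line $F_{n-1}^\perp$ span the subbundles $F_{n-k}^\perp$. These have degree $\deg F_{n-k}>0$ for $0<k<n$. By Lemma 8, the isomorphism carries $F_1$ to $F_{n-1}^\perp$.

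The adjoint of $L$ corresponds to a section of $M_1^\vee$ annihilating $\xi,\dots,\vartheta^{n-2}\xi$, that is, to a section of $F_{n-1}^\perp$. The solutions of $L$ and of its adjoint therefore differ by multiplication by one function on $C$. This is the asserted conjugation.

The character of $V_1$ is rational. Its Schur index divides $\dim\ker N=1$, so $V_1$ has a form over $\mathbb Q$. This form is a summand of $H_d(Y_t,\mathbb Q)$, and so it contains an invariant lattice. A subgroup of finite index of the monodromy group thus lies in $SL_n(\mathbb Z)$.

Let $n=2$. The invariant Hermitian form is unique up to a scalar, so it is the one defined by the determinant on the lattice. It is definite on $F_1$. Hence the ratio $\tau$ of the two periods of $\xi$ in an integral basis is never real.

Choose the basis so that its first vector is fixed by the monodromy at $o$, and so that $\operatorname{Im}\tau>0$. Then $e^{2\pi i\tau}=c\,q^\ell$ with $\ell\in\mathbb Q_{>0}$. Let $E_4$ be the Eisenstein series of weight four. The modular invariant of $\tau$ and the quotient $E_4(\tau)/f^4$ are single-valued on $C$. They are meromorphic at the punctures, since each puncture maps to a cusp or to an interior point [21]. So both are algebraic in $x$. The classical identity $E_4^{1/4}={}_2F_1([\frac1{12},\frac5{12}],[1];1728/j)$ gives formula (2). ∎

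### 7.3. Proof of Corollary 4

The Lucas congruences give $f^{p-1}\sum_{i<p}a_ix^i\equiv1 \pmod p$. This is condition (4) of Theorem 3.

Now assume only $a_{pm}\equiv a_m$. Every non-zero solution of $L$ in $\mathbb F_p((x))$ has valuation divisible by $p$. So the solutions form a line over $\mathbb F_p((x^p))$. As $L$ is an $\mathbb F_p(x^p)$-linear endomorphism of $\mathbb F_p(x)$, this line is spanned by a polynomial $b$. Write $f=b(x)g(x^p)$.

Keeping the exponents divisible by $p$ gives $f=b_0(x)g(x)$, with $b_0$ a polynomial. Hence $f=b\,(f/b_0)^p$, and $f^{p-1}\in\mathbb F_p(x)$. Theorem 2 gives $E=\mathbb Q$. ∎

## 8. Conclusion

For a MUM diagonal there are exactly two obstructions to modularity. The trace field depends only on the monodromy, and when it differs from $\mathbb Q$ it puts at least half of the primes into the denominators of the nome. Instability depends on the choice of the operator within its equivalence class, and it puts almost all primes there.

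We have not proved Christol's conjecture [17] that globally bounded D-finite series are diagonals. If it holds, the theorems apply to every irreducible MUM operator over $\mathbb Q(x)$, of order at least two, with a globally bounded solution. We have not made the finite set of exceptional primes explicit, and we have not treated the finer integrality of instanton numbers.

## Appendix A. Proof of Proposition 6

Write $f=\operatorname{Diag}(P/Q)$ in variables $z_0,\dots,z_m$, with $Q(0)\ne0$. Put
$$X_x=\{z_0\cdots z_m=x,\ Q\ne0\}.$$
Over a dense open subset of the line, this family has a smooth projective compactification whose boundary has relative normal crossings.

The local system $\mathbb L=H^m_c(X_x,\mathbb Q)\simeq H_m(X_x,\mathbb Q)(-m)$ is an admissible graded-polarisable variation of mixed Hodge structure [27, 28]. Its graded piece $\mathrm{Gr}^W_w\mathbb L$ is a subquotient of $H^w$ of the normalised $w$-dimensional strata of the compactification. In particular it is semisimple. It suffices to find $V$ in $\mathrm{Gr}^W_d\mathbb L$.

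Let $\psi\mathbb L$ be the limit mixed Hodge structure at $x=0$. The series $f$ is a period over the torus $\gamma$ on which all $|z_i|$ are equal. Integration over $\gamma$ is restriction to the Milnor fibre of $z_0\cdots z_m$ at the origin, whose $H^m$ is $\mathbb Q(-m)$. This restriction is a morphism of mixed Hodge structures, by the functoriality of nearby cycles [28]. So $\gamma$ defines a morphism $\mathbb Q(0)\to\psi\mathbb L$.

Let $G$ be the Zariski closure over $\mathbb Q$ of the monodromy of $\mathbb L$. Let $\mathrm{MT}$ be the Mumford–Tate group of $\psi\mathbb L$. It is connected and fixes $\gamma$.

Following André [29], we check that $\mathrm{MT}$ normalises $G$. By Chevalley's theorem, $G$ is the stabiliser of a rational line in a tensor space. The monodromy preserves a lattice, so it acts on this line by $\pm1$. Squaring, we see that $G$ is the stabiliser of a tensor $v$. By the theorem of the fixed part [27], the $G$-invariant tensors form a mixed Hodge substructure. So $G$ fixes $\mu v$ for every $\mu\in\mathrm{MT}$, and $\mu^{-1}G\mu=G$.

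Let $\Gamma\subset\psi\mathbb L$ be the span of the orbit $G\gamma$. Taking periods gives a surjection $\Gamma_{\mathbb C}\to V$ that sends $\gamma$ to a non-zero multiple of $f$. Let $\Gamma'$ be the intersection of the kernels of all $G$-maps from $\Gamma_{\mathbb C}$ to conjugates of $V$. It is defined over $\mathbb Q$ and does not contain $\gamma$. The quotient $(\Gamma/\Gamma')_{\mathbb C}$ is a sum of conjugates of $V$.

The group $\mathrm{MT}$ preserves $\Gamma$. Being connected, it fixes each of the finitely many isomorphism classes of simple constituents of $\Gamma_{\mathbb C}$, so it also preserves $\Gamma'$. Thus $\Gamma/\Gamma'$ is a subquotient of the mixed Hodge structure $\psi\mathbb L$, and the weight $0$ occurs in it.

The subspaces $\psi W_w\mathbb L$ are $G$-stable mixed Hodge substructures. Hence the weight $0$ occurs in one of the induced graded pieces $U=\mathrm{Gr}^W_w(\Gamma/\Gamma')$. This piece is a subquotient of $\psi\,\mathrm{Gr}^W_w\mathbb L$, both as a mixed Hodge structure and as a $G$-module. By semisimplicity, its weight filtration is the monodromy filtration centred at $w$.

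All Jordan blocks of the local monodromy on $U$ have size $d+1$, so the least weight of $U$ is $w-d$. Hence $w\le d$. Jordan blocks on $H^w$ have size at most $w+1$, so $w=d$. Finally, $U$ is defined over $\mathbb Q$ and contains a conjugate of $V$. It therefore contains $V$. ∎

## Appendix B. Proof of Lemma 9

Let $G^\circ$ be the identity component of the differential Galois group of $\bigoplus_sM_s$, and let $\mathfrak g$ be its Lie algebra. The singularities are regular, so the Galois group is the Zariski closure of the monodromy. The algebra $\mathfrak g$ acts by derivations on the Picard–Vessiot field, and the elements it annihilates are exactly the algebraic functions in that field.

By Lemma 5, the $V_s$ are irreducible and pairwise non-isomorphic $\mathfrak g$-modules. The determinants have finite order, so $\mathfrak g$ acts with trace zero on each $V_s$, and $\mathfrak g$ is semisimple.

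Complete $N\in\mathfrak g$ to an $\mathfrak{sl}_2$-triple $(N,Z,N^-)$ in $\mathfrak g$. Each $V_s$ is irreducible under this triple. Its top vector is $\lambda_{s,0}$, of $Z$-weight $d$, and
$$N^-\lambda_{s,0}\in d\,\lambda_{s,1}+\mathbb C\lambda_{s,0}.\tag{B.1}$$
Put $\rho=u_s/f$.

**(a)** If $\rho$ is algebraic, then $(g\lambda_{s,0})(\omega_s)=\rho\cdot(g\lambda_{1,0})(\xi)$ for all $g\in G^\circ$. By irreducibility, there is a $G^\circ$-isomorphism $\lambda\mapsto\lambda'$ from $V_1$ to $V_s$ with $\lambda'(\omega_s)=\rho\,\lambda(\xi)$. So $s=1$. The isomorphism fixes $\lambda_{1,0}$, so it is the identity by Schur's lemma. Thus $\omega_1=\rho\xi$.

**(b)** We have $N\rho=Z\rho=0$. By (B.1) and the hypothesis, $N^-\rho$ is a constant multiple of $\rho$. Hence
$$-2N^-\rho=[Z,N^-]\rho=0.$$
The annihilator of $\rho$ in $\mathfrak g$ is therefore a subalgebra containing the triple, and so it is an $\mathfrak{sl}_2$-submodule. It contains every element of positive $Z$-weight, because such an element annihilates both top vectors. It thus contains every non-trivial irreducible submodule of $\mathfrak g$.

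There is no trivial submodule: an element commuting with the triple acts on each $V_s$ as a scalar of trace zero. So $\mathfrak g\rho=0$. Then $\rho$ is algebraic, and (a) applies.

**(c)** The element $Z$ has distinct eigenvalues on each $V_s$, so its centraliser in $\mathfrak g$ is a Cartan subalgebra. Order the roots by their sign on $Z$. Then $\lambda_{s,0}$ is a highest weight vector, of weight $\mu_s$, say.

Put $w=\prod u_s^{c_s}$. If $\vartheta w/w$ is algebraic, then $G^\circ$ acts on $w$ by a character, which must be trivial. Hence $\sum c_s\mu_s=0$.

The simple roots take values in $\{0,1,2\}$ on $Z$. Here these values are even and non-zero, so they all equal $2$. The $Z$-eigenspace of $V_s$ for the eigenvalue $d-2$ is a line. So exactly one simple root is not orthogonal to $\mu_s$, and $\mu_s$ is a multiple of a fundamental weight. The multiple is determined by $\mu_s(Z)=d$. Since the $V_s$ are pairwise non-isomorphic, these fundamental weights are distinct. The $\mu_s$ are therefore linearly independent, and all $c_s$ vanish. ∎
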